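# Flat disc bundles over closed surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every orientation-preserving smooth action of a closed surface group of genus at least two on the circle extends to a smooth action on the disc. For a sphere of any dimension, the only obstruction to extending over the ball lies in the underlying smooth bundle. No stabilization of the base is needed. We also show that every integer is the Euler number of a real analytic action of such a group on the plane.

## Introduction

A group of homeomorphisms of the sphere $S^n$ acts on the ball $D^{n+1}$ by coning. The cone on a diffeomorphism is almost never differentiable at the origin, and this defect cannot always be repaired. Ghys [G] proved that the restriction homomorphism $\mathrm{Diff}_0(D^{n+1})\to \mathrm{Diff}_0(S^n)$ has no section. Mann and Nariman [MN] obtained similar obstructions for $3$-manifolds with boundary. One is thus led to ask which groups have the property that their actions on the sphere extend.

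For a free group one extends each generator separately. The next case is the fundamental group $\pi_g$ of a closed oriented surface $\Sigma_g$ of genus $g$, where the question is whether a flat sphere bundle over $\Sigma_g$ bounds a flat ball bundle. Bowden [B], using the stabilization technique of Kotschick and Morita [KM], showed that a flat circle bundle bounds a flat disc bundle *after handles are added to the base*. That theorem changes the group, and leaves open whether the given action of $\pi_g$ extends.

In this note we answer the question for $g\geq 2$. All diffeomorphisms are orientation-preserving, and are of class $C^\infty$ unless otherwise stated.

**Theorem 1.** *Let $g\geq 2$ and $n\geq 1$. A homomorphism $\rho\colon \pi_g\to \mathrm{Diff}_+(S^n)$ extends to a homomorphism $\pi_g\to \mathrm{Diff}_+(D^{n+1})$ if and only if the associated sphere bundle over $\Sigma_g$ is the fibrewise boundary of a smooth $D^{n+1}$-bundle. The extension can be chosen to agree with the cone on $\rho$ near the boundary.*

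For $n\leq 3$ the inclusion $SO(n+1)\to\mathrm{Diff}_+(S^n)$ is a homotopy equivalence. This is elementary for $n=1$, and is due to Smale [S] for $n=2$ and to Hatcher [H] for $n=3$. In these dimensions the condition on the bundle always holds.

**Corollary.** *For $g\geq 2$, every orientation-preserving smooth action of $\pi_g$ on $S^1$, $S^2$ or $S^3$ extends smoothly to the ball. In particular, every oriented flat circle bundle over $\Sigma_g$ bounds a flat disc bundle over the same base.*

Our second result concerns the open disc. Calegari [C], starting from an example of Bestvina built out of a dilation and Dehn twists, proved that every integer is the Euler number of a smooth action of $\pi_g$ on $\mathbf R^2$ when $g\geq 2$. He also proved that the Euler number of a $C^1$ action of $\pi_1=\mathbf Z^2$ vanishes. His smooth examples use cut-off functions. We show that they are not needed.

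**Theorem 2.** *For every $g\geq 2$ and every integer $e$ there is a real analytic action of $\pi_g$ on $\mathbf R^2$ with Euler number $e$.*

Hence Milnor's inequality [Mi] for linear flat plane bundles has no analogue for real analytic ones.

Both proofs read the surface relation as the assertion that two contractions are conjugate. The main step is Proposition 1.3. It says that a contraction, perturbed by an arbitrary compactly supported isotopy, is conjugate to the same contraction perturbed by one commutator of arbitrarily small support. Moving supports along a contraction is the device behind Mather's rolling-up construction [Ma]. Merging commutators with disjoint supports into a single one is familiar from Burago, Ivanov and Polterovich [BIP] and Tsuboi [Ts].

We choose lifts of the generators in Section 2, and prove the theorems in Sections 3 and 4. Section 5 contains remarks on what is not covered here.

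## 1. Perturbations of a contraction

Throughout the paper $m=n+1\geq 2$ and $[x,y]=xyx^{-1}y^{-1}$. For an open set $U\subset\mathbf R^m$ we denote by $G(U)$ the group of diffeomorphisms of $\mathbf R^m$ with compact support in $U$. We denote by $G_0(U)$ the subgroup of those isotopic to the identity by an isotopy with compact support in $U$. We abbreviate $G=G(\mathbf R^m)$ and $G_0=G_0(\mathbf R^m)$. Both are normal in the group of all diffeomorphisms of $\mathbf R^m$.

**Theorem 1.1** (Thurston [Th]). *If $U$ is an open ball, every element of $G_0(U)$ is a product of commutators of elements of $G_0(U)$.*

Let $A$ be a diffeomorphism of $\mathbf R^m$. For $k,k'\in G$ we write $k\sim_A k'$ if
$$kA=v\,k'A\,v^{-1}\quad\text{for some } v\in G.$$
This is an equivalence relation. Taking $v=k_1$, we find
$$k_1k_2\ \sim_A\ k_2\,(Ak_1A^{-1})\qquad (k_1,k_2\in G).$$
We use this in two ways. First, with $k_2=1$, iteration gives
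$$k\ \sim_A\ A^jkA^{-j}\qquad (j\geq 0). \tag{1.1}$$
Second, with $k_1=A^{-1}cA$ and $k_2=w$, it gives
$$wc\ \sim_A\ w\,(A^{-1}cA)\qquad\text{whenever $A^{-1}cA$ commutes with $w$.} \tag{1.2}$$

We begin with a dilation $\delta(x)=\lambda x$, where $0<\lambda<1$.

**Lemma 1.2.** *For every $k\in G_0$ there are $X,Y\in G$ such that $k\sim_\delta[X,Y]$.*

*Proof.* Choose a ball $U=\{|x|<R\}$ with $k\in G_0(U)$, and a round open ball $W$ contained in the shell $\{R<|x|<R/\lambda\}$. The balls $W_s:=\delta^{-s}W$, $s\geq 0$, are disjoint from each other and from $U$.

Choose $y\in G$ with $y(U)\subset W$. Then $yky^{-1}\in G_0(W)$, so Theorem 1.1 gives
$$k=[k,y]\cdot yky^{-1}=[k,y]\,c_1c_2\cdots c_q,\qquad c_i=[x_i,y_i],\quad x_i,y_i\in G(W).$$
The element $[k,y]=k\cdot yk^{-1}y^{-1}$ is supported in $U\cup W$. Choose $N\geq 0$ so that $W_s$ is disjoint from the support of $y$ for all $s>N$. For $u\in G(W)$ we write $u^{(s)}:=\delta^{-s}u\delta^{s}\in G(W_s)$.

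We claim that
$$k\ \sim_\delta\ [k,y]\,c_1\cdots c_i\prod_{j>i}c_j^{(N+j)}\qquad (0\leq i\leq q). \tag{1.3}$$
For $i=q$ this is an equality. Suppose that it holds for some $i\geq 1$. Since $c_i$ commutes with each $c_j^{(N+j)}$, the right-hand side equals $wc_i$, where
$$w:=[k,y]\,c_1\cdots c_{i-1}\prod_{j>i}c_j^{(N+j)}.$$
The support of $w$ lies in $U\cup W\cup\bigcup_{j>i}W_{N+j}$. Hence $w$ commutes with $c_i^{(s)}$ for $1\leq s\leq N+i$. Applying (1.2) $N+i$ times, we obtain $wc_i\sim_\delta wc_i^{(N+i)}$. This is (1.3) for $i-1$, and the claim follows.

Now put
$$X:=k\prod_{j=1}^q x_j^{(N+j)},\qquad Y:=y\prod_{j=1}^q y_j^{(N+j)}.$$
The balls $W_{N+1},\dots,W_{N+q}$ are disjoint from each other and from the supports of $k$ and $y$. Therefore
$$[X,Y]=[k,y]\prod_{j=1}^q c_j^{(N+j)},$$
which is the right-hand side of (1.3) for $i=0$. $\square$

**Proposition 1.3.** *Let $A$ be a diffeomorphism of $\mathbf R^m$ such that $|A(x)|\leq |x|/2$ for all $x$, and such that $A=\delta$ on an open ball $U$ centred at the origin. Then for every $k\in G_0$ there are $X,Y\in G(U)$ such that $k\sim_A[X,Y]$.*

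*Proof.* Every compact set is carried into $U$ by a high power of $A$. By (1.1) we may therefore assume that $k\in G_0\cap G(U)$. Since $\delta(U)\subset U$, we have
$$AuA^{-1}=\delta u\delta^{-1}\in G(U)\qquad\text{for all } u\in G(U). \tag{1.4}$$

By Lemma 1.2 there are $v,X,Y\in G$ with
$$k=v\,[X,Y]\,(\delta v^{-1}\delta^{-1}).$$
Conjugate this equation by $\delta^j$, and indicate the conjugates by a subscript $j$. For large $j$ the elements $v_j$, $X_j$ and $Y_j$ lie in $G(U)$. By (1.4) the equation then becomes
$$A^jkA^{-j}=v_j\,[X_j,Y_j]\,(Av_j^{-1}A^{-1}).$$
Thus $A^jkA^{-j}\sim_A[X_j,Y_j]$, and (1.1) completes the proof. $\square$

## 2. Conical lifts

We use the presentation of $\pi_g$ with generators $a,b,a_2,b_2,\dots,a_g,b_g$ and the single relation $[b,a]=\prod_{i=2}^g[a_i,b_i]$. We write it as
$$bab^{-1}=fa,\qquad f:=\prod_{i=2}^g[a_i,b_i]. \tag{2.1}$$

The *cone* on $s\in\mathrm{Diff}_+(S^n)$ is the diffeomorphism $rx\mapsto r\,s(x)$ of $\mathbf R^m\setminus\{0\}$, where $r>0$ and $x\in S^n$. A *conical lift* of $s$ is a diffeomorphism of $\mathbf R^m$ that agrees with this cone outside a compact set. Cones commute with every *radial* map $rx\mapsto\varphi(r)x$, and in particular with dilations.

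**Lemma 2.1.** *Suppose that the sphere bundle of $\rho$ bounds a smooth ball bundle. Then the images of the generators under $\rho$ have conical lifts $A_0,B,A_2,B_2,\dots,A_g,B_g$ with the following properties.*

1. *Each of them is the identity near the origin.*
2. *If $F:=\prod_{i=2}^g[A_i,B_i]$, then $F\,[B,A_0]^{-1}\in G_0$.*

*Proof.* Choose a fibrewise collar of the boundary of the ball bundle. Identify the fibre over the base point with $D^m$ so that its collar is the radial one. Extend the flat connection of the boundary over the collar as a product. After shrinking the collar, extend it to a connection on the whole bundle by a partition of unity.

The holonomy along any loop is a diffeomorphism of $D^m$ that is a cone on the collar, so it extends to a conical lift. We take the holonomies along loops representing the generators. Then $F[B,A_0]^{-1}$ is the holonomy along a null-homotopic loop. The connection is flat on the collar, so a null-homotopy of this loop gives an isotopy from $F[B,A_0]^{-1}$ to the identity that is stationary on the collar. This proves (2).

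By the disc theorem, each lift can be made the identity near the origin by multiplying it by an element of $G_0$. Since $G_0$ is normal, property (2) is preserved. $\square$

## 3. Proof of Theorem 1

An action on the ball defines a smooth ball bundle, so the condition is necessary. Assume conversely that it holds, and take the lifts of Lemma 2.1. We proceed in three steps.

*Step 1. We turn one generator into a contraction.* The map $A_0$ preserves the norm near the origin and outside a compact set. Hence $|A_0(x)|\leq C|x|$ for some constant $C\geq 1$. Let $\delta$ be the dilation by $\lambda=1/(2C)$, and put
$$A:=\delta A_0 .$$
Then $|A(x)|\leq|x|/2$. Choose an open ball $U$ about the origin on which all the lifts are the identity. We have $A=\delta$ on $U$.

Let $\delta_t$ be the dilation by $t\in[\lambda,1]$. Dilations commute with cones, and $\rho$ satisfies (2.1). It follows that the diffeomorphisms $F[B,\delta_tA_0]^{-1}$ are the identity outside a common compact set. By Lemma 2.1(2) they all lie in $G_0$. Put
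$$k:=B^{-1}\,F[B,A]^{-1}\,B\in G_0 .$$
Since $[B,A]^{-1}BAB^{-1}=A$, we have
$$FA=B\,(kA)\,B^{-1}. \tag{3.1}$$

*Step 2. We correct the relation.* By Proposition 1.3 there are $v\in G$ and $X,Y\in G(U)$ with
$$kA=v\,[X,Y]A\,v^{-1}. \tag{3.2}$$
Define
$$A':=[X,Y]A,\qquad B':=Bv,\qquad A_g':=A_gY,\qquad B_g':=B_gX,$$
and keep $A_i':=A_i$ and $B_i':=B_i$ for $2\leq i<g$. This is where we use $g\geq 2$.

The maps $A_g$ and $B_g$ are the identity on $U$, so they commute with $X$ and $Y$. Consequently
$$F':=\prod_{i=2}^g[A_i',B_i']=F\,[Y,X].$$
From (3.1) and (3.2) we obtain
$$F'A'=FA=B'A'B'^{-1}. \tag{3.3}$$
Thus the primed diffeomorphisms define an action of $\pi_g$ on $\mathbf R^m$. All of them except $A'$ are conical lifts of the corresponding values of $\rho$, and $\delta^{-1}A'$ is a conical lift of $\rho(a)$.

*Step 3. We remove the dilation near infinity.* Choose $R$ so that $B'$ and all the $A_i'$ and $B_i'$ are cones on $\{|x|\geq R\}$. They then preserve the ball $\{|x|\leq R\}$. Let $\varepsilon$ be a radial diffeomorphism of $\mathbf R^m$ that is the identity on this ball and equals $\delta^{-1}$ outside a compact set. It commutes with $B'$ and with $F'$. Hence (3.3) gives
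$$B'(\varepsilon A')B'^{-1}=\varepsilon F'A'=F'(\varepsilon A').$$
So the assignment
$$a\mapsto\varepsilon A',\qquad b\mapsto B',\qquad a_i\mapsto A_i',\qquad b_i\mapsto B_i'$$
is an action of $\pi_g$ in which every generator acts by a conical lift of its value under $\rho$.

This action preserves every sufficiently large ball centred at the origin, and is the cone on $\rho$ near the boundary of such a ball. Rescaling one of them to $D^m$ gives the required extension. This completes the proof of Theorem 1. $\square$

## 4. Proof of Theorem 2

Put $m=2$. We first recall how the Euler number is computed.

Let $P=\mathbf R^2\times GL_2^+(\mathbf R)$ be the oriented frame bundle of the plane. Let $\widetilde P$ be its universal cover, and let $z$ generate the deck group. A diffeomorphism $u$ acts on $P$ by its derivative, and this action has lifts $\tilde u$ to $\widetilde P$. The lifts form a central extension of $\mathrm{Diff}_+(\mathbf R^2)$ by $\langle z\rangle$, whose class is the Euler class. A commutator $[\tilde u,\tilde v]$ does not depend on the choice of lifts.

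Suppose that $[B,A]=[X,Y]$. Then we have an action of $\pi_g$ given by
$$a\mapsto A,\qquad b\mapsto B,\qquad a_2\mapsto X,\qquad b_2\mapsto Y,$$
with the other generators acting trivially. Up to a universal sign, its Euler number is the integer $e$ defined by
$$[\widetilde B,\widetilde A]^{-1}[\widetilde X,\widetilde Y]=z^e. \tag{4.1}$$

**Lemma 4.1.** *For every integer $e$ there are real analytic diffeomorphisms $X,Y$ of $\mathbf R^2$ such that $F:=[X,Y]$ has the following properties.*

1. *$F(0)=0$ and $DF(0)=I$.*
2. *$|F(x)|\leq 4|x|$ for all $x$.*
3. *$[\widetilde X,\widetilde Y]$ acts as $z^e$ on the fibre of $\widetilde P$ over the origin.*

*Proof.* We first construct smooth maps with these properties. In polar coordinates put
$$X_0(r,\theta):=(r,\theta+2\pi e\,\chi(r)),$$
where $\chi$ is smooth, equal to $1$ for $r\leq 1$, and equal to $0$ for $r\geq 2$. Choose $Y_0\in G$ carrying the disc $\{r\leq 2\}$ into a round disc $W\subset\{2<r<3\}$. Then
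$$F_0:=[X_0,Y_0]=X_0\cdot Y_0X_0^{-1}Y_0^{-1}$$
is supported in $\{1\leq r\leq 3\}$. Hence it satisfies (1), and $|F_0(x)|\leq 3|x|$.

Take the lift $\widetilde X_0$ that is the identity over $\{r\geq 2\}$. It acts as $z^e$ over the origin. On the other hand, $\widetilde Y_0\widetilde X_0^{-1}\widetilde Y_0^{-1}$ is the identity over the complement of $W$. This proves (3) for $X_0$ and $Y_0$.

The $1$-jet of $F_0$ at the origin is determined by the $1$-jets of $X_0$ and $Y_0$ on a finite set $S$. Convolve the compactly supported maps $X_0-\mathrm{id}$ and $Y_0-\mathrm{id}$ with a narrow Gaussian, and add back the identity. This gives real analytic maps that are as close as we please to $X_0$ and $Y_0$ in the uniform $C^1$ norm. We then add small linear combinations of finitely many fixed maps of the form $p(x)\exp(-|x|^2)$, with $p$ polynomial, to restore the original $1$-jets on $S$. Denote the resulting maps by $X$ and $Y$.

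If the approximation is close enough, the maps
$$X_t:=(1-t)X_0+tX,\qquad Y_t:=(1-t)Y_0+tY\qquad(0\leq t\leq 1)$$
are diffeomorphisms. Indeed, $X_tX_0^{-1}$ and $Y_tY_0^{-1}$ have derivative uniformly close to $I$.

The $1$-jets of $X_t$ and $Y_t$ on $S$ do not depend on $t$, so every $[X_t,Y_t]$ satisfies (1). Therefore $[\widetilde X_t,\widetilde Y_t]$ acts over the origin as a power of $z$. By continuity that power is constant, which proves (3).

Finally, $DF$ is uniformly close to $DF_0$, because $X_0^{\pm1}$ and $Y_0^{\pm1}$ have bounded, uniformly continuous derivatives. Since $F(0)=F_0(0)$, we may assume $|F(x)-F_0(x)|\leq|x|$. This gives (2). $\square$

We now prove Theorem 2. Let $\delta$ be the dilation by $1/8$, and put $T:=F\delta$. This is a real analytic diffeomorphism with
$$|T(x)|\leq|x|/2,\qquad DT(0)=\delta .$$

We use Poincaré's linearization theorem (see [A]). It states that an analytic germ whose multipliers lie in the punctured unit disc and satisfy no resonance is analytically conjugate to its linear part. The conjugacy tangent to the identity is unique, so it is real if the germ is real.

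There is no resonance here, since $(1/8)^j\neq 1/8$ for $j\geq 2$. Hence there is a real analytic germ $B_0$ with
$$B_0(0)=0,\qquad DB_0(0)=I,\qquad B_0\delta=TB_0 .$$
For $x\in\mathbf R^2$ define
$$B(x):=T^{-j}B_0\delta^{j}(x)\qquad(j\gg0).$$
This does not depend on $j$. All orbits of $T$ converge to the origin, so $\delta^{-j}B_0^{-1}T^j$ defines an inverse in the same way. Thus $B$ is a real analytic diffeomorphism of the plane with $B\delta B^{-1}=F\delta$. In other words,
$$[B,\delta]=[X,Y].$$

The maps $B$ and $\delta$ fix the origin, with derivatives $I$ and $\tfrac18I$. Hence $[\widetilde B,\tilde\delta]$ is the identity on the fibre of $\widetilde P$ over the origin. Evaluating (4.1) on this fibre with $A=\delta$ and using Lemma 4.1(3), we find that the exponent is $e$. Since $e$ was arbitrary, Theorem 2 is proved. $\square$

## 5. Concluding remarks

The two handles of $\Sigma_2$ play different roles. The first supplies a contraction together with the map that conjugates it, and the second supplies a commutator. Our argument therefore says nothing about $g=1$. In particular, it does not decide whether every pair of commuting smooth diffeomorphisms of the circle extends to a commuting pair on the disc. For Theorem 2 the restriction $g\geq 2$ is necessary, by Calegari's vanishing theorem [C].

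The extension in Theorem 1 cannot in general have a global fixed point. For $n=1$, the derivative at such a point would give a linear flat plane bundle with the same Euler number as $\rho$. Milnor's inequality [Mi] bounds that number by $g-1$ in absolute value, whereas a Fuchsian action has Euler number $\pm(2g-2)$. In our construction the fixed point is lost in Lemma 1.2, where $y$ moves the origin.

Finally, the proof of Theorem 1 uses disjoint supports in an essential way. We have not shown that a real analytic action on the circle extends real analytically to the closed disc. The argument of Section 4 works because nothing is prescribed at infinity.
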